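\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}

\begin{document}

\title[A sixth moment for $\rm GL_2\times GL_2$ $L$-functions]
{A Weyl-strength sixth moment for $\rm GL_2\times GL_2$ $L$-functions in the depth aspect}
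\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix two Hecke cusp forms $f$ and $g$ of level one, holomorphic or Maass, and let
$q=p^n$, where $p$ is any prime and $n\geq2$. We prove that
\[
\sideset{}{^*}\sum_{\chi\bmod q}|L(1/2,f\otimes g\otimes\chi)|^6
\ll_{f,g}p^2q^4(\log q)^{12}.
\]
For fixed $p$, every central value therefore satisfies the Weyl bound
$q^{2/3+\varepsilon}$, and all but $O(q^{6\delta+\varepsilon})$ of them are at most
$q^{2/3-\delta}$. The main step is a bound for the eigenvalues of a Gram matrix
indexed by pairs of vertices of the Bruhat--Tits tree, proved by induction on $n$.
\end{abstract}

\maketitle

\section{Introduction}

An $L$-function of analytic conductor $\mathcal Q$ satisfies the Weyl bound if its
central value is $O(\mathcal Q^{1/6+\varepsilon})$. In a family one can ask for more,
namely for a moment estimate
\begin{equation}\label{strength}
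\sum_{\pi}|L(1/2,\pi)|^{A}\ll\mathcal Q^{A/6+\varepsilon},
\end{equation}
in which the whole sum is no larger than the Weyl bound allows a single term to be.
Such an estimate contains the Weyl bound, and shows that very few members of the family
come close to it. The prototype is Heath-Brown's twelfth moment of the zeta
function~\cite{HB}. We prove an estimate of this kind for twists of Rankin--Selberg
$L$-functions in the depth aspect.

Throughout, $f$ and $g$ are Hecke cusp forms for ${\rm SL}_2(\Z)$, each holomorphic or
Maass, with normalized Hecke eigenvalues $\lambda_f(m)$ and $\lambda_g(m)$. For a
primitive character $\chi$ modulo $q=p^n$, the function
\[
L(s,f\otimes g\otimes\chi)=L(2s,\chi^2)\sum_{m\geq1}
\frac{\lambda_f(m)\lambda_g(m)\chi(m)}{m^s}
\]
has conductor $q^4$. Thus the convexity bound is $q^{1+\varepsilon}$ and the Weyl bound
is $q^{2/3+\varepsilon}$.

\begin{theorem}\label{main}
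Let $p$ be a prime and let $q=p^n$ with $n\geq2$. Then
\[
\sideset{}{^*}\sum_{\chi\bmod q}|L(1/2,f\otimes g\otimes\chi)|^6
\ll_{f,g}p^2q^4(\log q)^{12},
\]
where the sum runs over the primitive characters.
\end{theorem}

\begin{corollary}\label{cor}
Let $q$ be as above.
\begin{enumerate}
\item Every primitive character $\chi$ modulo $q$ satisfies
\[
L(1/2,f\otimes g\otimes\chi)\ll_{f,g}p^{1/3}q^{2/3}(\log q)^2.
\]
\item For $\delta>0$, the number of primitive $\chi$ modulo $q$ with
$|L(1/2,f\otimes g\otimes\chi)|>q^{2/3-\delta}$ is
$O_{f,g}\big(p^2q^{6\delta}(\log q)^{12}\big)$.
\end{enumerate}
\end{corollary}

The starting point for this work is the theorem of Zhu~\cite{Z} that, for odd $p$,
\[
L(1/2,f\otimes g\otimes\chi)\ll_{f,g,\varepsilon}q^{9/10+\varepsilon}.
\]
Corollary~\ref{cor}\,(1) lowers the exponent to $2/3$ for fixed $p$, and to $5/6$
uniformly in $p$ and $n\geq2$. Theorem~\ref{main} is considerably stronger than this
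pointwise bound. Indeed, the large sieve bounds the second moment by
$q^{2+\varepsilon}$. Combined with the Weyl bound, this gives only
$q^{14/3+\varepsilon}$ for the sixth moment, and it leaves room for $q^{2/3+2\delta}$
exceptional characters in Corollary~\ref{cor}\,(2).

\begin{remark}
Holomorphic and Maass forms are treated together, and $p=2$ is allowed. The proof uses no
trace formula and no bound towards the Ramanujan conjecture.
\end{remark}

\begin{remark}
One would like the exceptional set in Corollary~\ref{cor}\,(2) to be empty for some
$\delta>0$ when $p$ is fixed and $n$ is large. We have not been able to prove this. We
also obtain nothing for prime moduli. Finally, the exact counterpart in degree four of
Heath-Brown's theorem would be \eqref{strength} with $A=3$, whereas we reach $A=6$.
\end{remark}

\subsection{A brief history}
In the depth aspect, Mili\'cevi\'c~\cite{MD} went below the Weyl exponent for
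$L(1/2,\chi)$, and Blomer and Mili\'cevi\'c~\cite{BM} reached it for
$L(1/2,f\otimes\chi)$. Mili\'cevi\'c and White~\cite{MW} proved \eqref{strength} with
$A=12$ for Dirichlet $L$-functions to prime power moduli; see~\cite{MZ2} for recent work
on this moment. For $L(1/2,f\otimes g\otimes\chi)$, subconvexity follows from the general
theorem of Michel and Venkatesh~\cite{MV}. The delta method led to the bound
$p^{3/4}q^{15/16+\varepsilon}$ of Sun~\cite{S} and then to Zhu's bound. By spectral
reciprocity, Miao~\cite{Mi} obtained $q^{1-25/192+\varepsilon}$ when $f$ and $g$ are
holomorphic.

More is known in the archimedean aspects. After the work of Bernstein and
Reznikov~\cite{BR}, Blomer, Jana and Nelson~\cite{BJN} proved the Weyl bound for triple
product $L$-functions with two fixed forms. Their result includes
$L(1/2+it,f\otimes g)\ll(1+|t|)^{2/3+\varepsilon}$. Adve et al.~\cite{A} reached the Weyl
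bound for trilinear periods by the conformal bootstrap, and Wang~\cite{W} proved it for
$L(1/2,f\otimes g)$ when both spectral parameters grow generically. Miao and
Zhang~\cite{MZ1} treated triple products with one form of level $p^3$. Closest in spirit
to Theorem~\ref{main} is Jutila's bound $T^{4+\varepsilon}$ for the twelfth moment of
central values of Hecke $L$-functions~\cite{J}, which Humphries and Khan~\cite{HK}
carried over to the weight aspect.

\subsection{Principle of the proof}
In this sketch we ignore logarithms and powers of $p$. Each of the roughly $q$ vertices
$a$ at distance $n$ from the root of the tree of ${\rm PGL}_2(\mathbb Q_p)$ gives
translates $\phi_a$ of $f$ and $\psi_a$ of $g$. Consider the Gram matrix of the $q^2$
bounded functions $\phi_a\overline{\psi_b}$. A central value with $|L|^2\geq q\Delta$
forces about $q$ eigenvalues of this matrix to be at least $\Delta$. It therefore
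suffices to show that at most $q^2\Delta^{-3}$ eigenvalues are so large.

Let $\Delta=p^d$, and cut the matrix into blocks according to the ancestors of $a$ and
$b$ at depth $d$. There are $\Delta^2$ blocks, but their ranges overlap only $\Delta$
times. When $\Delta=q^{1/3}$, each block is a convolution operator, and its norm is
bounded by an $L^4$-norm which we show to be $O(1)$. This gives the Weyl bound. For
smaller $\Delta$, we estimate the further entries of a block in mean square, using
\begin{equation}\label{regroup}
\langle\phi_a\overline{\psi_b},\phi_{a'}\overline{\psi_{b'}}\rangle
=\langle\phi_a\overline{\phi_{a'}},\psi_b\overline{\psi_{b'}}\rangle .
\end{equation}
The right side leads to Gram matrices of the same kind at depth at most $n-d$, so we can
argue by induction.

Several of these ideas are borrowed. The use of \eqref{regroup} to bound periods comes
from~\cite{BR} and~\cite{MV}, and~\cite{A} shows that it yields the archimedean Weyl
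bound when combined with positivity. Localizing at the scale $q^{1/3}$ imitates the choice
of test vectors in~\cite{BR} and~\cite{BJN}. Counting large values through the mean
square of a self-dual reciprocity formula is the strategy of~\cite{J} and~\cite{HK}. Here
the reciprocity formula is replaced by an inequality between finite matrices,
Lemma~\ref{tail}.

\section{Preliminaries and Notation}

\subsection{Notation}
We put $e(x)=e^{2\pi ix}$. Implied constants may depend on $f$ and $g$ wherever these
forms occur, and are otherwise absolute.

To a finite family $\mathcal F$ of vectors in a Hilbert space we attach the positive
operator $A[\mathcal F]=\sum_{F\in\mathcal F}\langle\,\cdot\,,F\rangle F$. It has the
same non-zero eigenvalues as the Gram matrix of $\mathcal F$. For an orthogonal
projection $P$ and a second family $\mathcal F'$ we have
\begin{equation}\label{traces}
\tr(PA[\mathcal F])=\sum_{F\in\mathcal F}\|PF\|^2,\qquad
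\tr(A[\mathcal F]A[\mathcal F'])=\sum_{F\in\mathcal F}\sum_{F'\in\mathcal F'}
|\langle F,F'\rangle|^2 .
\end{equation}
We write $\|\cdot\|_{\HS}$ for the Hilbert--Schmidt norm and $A_+$ for the positive part
of a self-adjoint operator $A$.

\begin{lemma}\label{positive}
Let $A$ and $E$ be self-adjoint of finite rank, let $T\geq0$, and suppose that
$A\leq T+E$. Then $\|(A-T)_+\|_{\HS}\leq\|E\|_{\HS}$.
\end{lemma}

\begin{proof}
If $F_i$ are orthonormal eigenvectors of $A$ with eigenvalues $\lambda_i>T$, then
$0<\lambda_i-T\leq\langle EF_i,F_i\rangle$. Now square and sum over $i$.
\end{proof}

\subsection{The tree}
Let $G={\rm PGL}_2(\mathbb Q_p)$ and $K={\rm PGL}_2(\Z_p)$, and let $K(r)\subset K$ be
the kernel of reduction modulo $p^r$. Put
\[
\bn(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad
\bn^-(t)=\begin{pmatrix}1&0\\t&1\end{pmatrix},\qquad
\ba(t)=\begin{pmatrix}t&0\\0&1\end{pmatrix}.
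\]
The set $G/K$ is the vertex set of a $(p+1)$-regular tree with root $K$. For $r\geq1$,
the set $\cS_r$ of vertices of depth $r$ is identified $K$-equivariantly with
$\mathbb P^1(\Z/p^r\Z)$. Passing to the ancestor of depth $d$ is reduction modulo $p^d$.
For $r\geq2$, the \emph{siblings} of $a\in\cS_r$ are the $p$ vertices of $\cS_r$,
including $a$, with the same ancestor of depth $r-1$.

We write $[k]_r$ and $[l]_r^*$ for the lines spanned by the columns ${}^t(k,1)$ and
${}^t(1,l)$, and omit $r$ when it is clear. Then $[k]_r=\bn(k)\ba(p^r)K$ and
$[0]_r^*=\ba(p^{-r})K$. For $t\in\Z_p$, $x\in\Z_p^\times$ and $p\mid l$,
\begin{equation}\label{action}
\bn(t)[k]=[k+t],\quad \bn(t)[l]^*=\Big[\frac{l}{1+tl}\Big]^*,\quad
\ba(x)[k]=[xk],\quad \ba(x)[l]^*=[l/x]^* .
\end{equation}
Let $\Omega_r$ be the set of pairs in $\cS_r\times\cS_r$ with distinct ancestors of depth
$1$. The group $K$ is transitive on $\Omega_r$, and
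\begin{equation}\label{sizes}
|\cS_r|=(p+1)p^{r-1}\leq\tfrac32p^r,\qquad|\Omega_r|=|\cS_{2r}| .
\end{equation}

\subsection{Products of translates}
Let $G_\infty={\rm PGL}_2^+(\mathbb R)$. Let $\Gamma\subset G_\infty\times G$ be the
diagonal image of the group of matrices over $\Z[1/p]$ with determinant in $p^{\Z}$.
Since $G=\Gamma K$ and $\Gamma\cap K={\rm PSL}_2(\Z)$, the space
\[
X=\Gamma\backslash(G_\infty\times G)={\rm PSL}_2(\Z)\backslash(G_\infty\times K)
\]
has an invariant probability measure. The group $G$ acts on functions by
$(\sigma F)(x)=F(x\sigma)$, preserving all $L^k$-norms. For a compact subgroup
$U\subset G$, let $P_U$ be the orthogonal projection of $L^2(X)$ onto the $U$-invariant
functions.

We call a measurable function $\phi$ on $X$ \emph{admissible} if it is $K$-invariant and
$|\phi|\leq1$. The $K$-invariant functions on $X$ are just the functions on
${\rm PSL}_2(\Z)\backslash G_\infty$. For a vertex $a=\sigma K$ put $\phi_a=\sigma\phi$,
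and for $a\in\cS_r$ with $r\geq2$ put
\[
\phi_a^\flat=\phi_a-\frac1p\sum_{a'\text{ sibling of }a}\phi_{a'} .
\]
Then $|\phi^\flat_a|\leq2$, we have $\kappa\phi_a^\flat=\phi_{\kappa a}^\flat$ for
$\kappa\in K$, and
\begin{equation}\label{meanzero}
\sum_{a'\text{ sibling of }a}\phi^\flat_{a'}=0 .
\end{equation}
The siblings of $a$ depend only on the last two edges of the path from the root to $a$.
Hence
\begin{equation}\label{reroot}
\phi_a^\flat=\sigma\phi^\flat_{\sigma^{-1}a}\qquad
\text{if $\sigma K$ is an ancestor of $a$ at distance at least $2$ from $a$.}
\end{equation}
For admissible $\phi,\psi$ and $r\geq2$ we define
\[
F_{ab}=\phi_a^\flat\overline{\psi_b^\flat},\qquad
A_r=A_r(\phi,\psi)=A\big[(F_{ab})_{(a,b)\in\Omega_r}\big].
\]
The operator $A_r$ on $L^2(X)$ commutes with $K$, and
\begin{equation}\label{trace1}
\tr A_r\leq16|\Omega_r|\leq24p^{2r}.
\end{equation}

Let $1\leq d\leq r/2$. The map $Y\mapsto1+p^{r-d}Y$ is a homomorphism from the additive
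group $M_2(\Z/p^d\Z)$ to $K/K(r)$, trivial on scalars. The space of $K(r)$-invariant
functions in $L^2(X)$ is therefore the orthogonal sum of the spaces
\[
\cH_{r,d}(Z)=\big\{F\in L^2(X)^{K(r)}:\ (1+p^{r-d}Y)F=e\big(\tr(ZY)/p^d\big)F
\text{ for all }Y\big\},
\]
where $Z\in M_2(\Z/p^d\Z)$ has trace zero. For $\kappa\in K$ we have
$\kappa\cH_{r,d}(Z)=\cH_{r,d}(\kappa Z\kappa^{-1})$.

\begin{lemma}\label{support}
Let $1\leq d\leq r/2$, and let $(a,b)\in\Omega_r$ have ancestors $(v,w)\in\Omega_d$. Then
$F_{ab}$ lies in the sum of those $\cH_{r,d}(Z)$ for which $Z$ is invertible and $Zv=w$.
\end{lemma}

\begin{proof}
After applying an element of $K$, we may assume that $a=[0]$ and $b=[0]^*$. Then
$1+p^{r-d}Y$ sends $a$ to $[p^{r-d}Y_{12}]$ and $b$ to $[p^{r-d}Y_{21}]^*$. So the
projection of $F_{ab}$ to $\cH_{r,d}(Z)$ is the mean over $Y$ of
\[
e\big(-\tr(ZY)/p^d\big)\,\phi^\flat_{[p^{r-d}Y_{12}]}\,
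\overline{\psi^\flat_{[p^{r-d}Y_{21}]^*}} .
\]
The sums over $Y_{11}$ and $Y_{22}$ vanish unless $Z_{11}=Z_{22}=0$. By
\eqref{meanzero}, the sums over $Y_{12}$ and $Y_{21}$ vanish unless $Z_{21}$ and $Z_{12}$
are units. Such a $Z$ is invertible and sends $[0]_d$ to $[0]_d^*$.
\end{proof}

The next lemma says that only a small part of $A_r$ is invariant under a unipotent
subgroup.

\begin{lemma}\label{fraction}
Let $r\geq2$ and $1\leq\ell\leq r$, and let $U$ be a $K$-conjugate of
$\bn(p^{r-\ell}\Z_p)$. Then for every integer $k\geq1$,
\[
\tr(P_UA_r^k)\leq\frac{12}{|\cS_\ell|}\tr A_r^k .
\]
\end{lemma}

\begin{proof}
Let $\mathcal R$ be the sum of the spaces $\cH_{r,1}(Z)$ with $Z$ invertible. It is
$K$-stable, and it contains the range of $A_r$ by Lemma~\ref{support}. For
$w=\kappa[0]_\ell^*\in\cS_\ell$, the image $U_w$ of
$\kappa\bn(p^{r-\ell}\Z_p)\kappa^{-1}$ in $K/K(r)$ depends only on $w$. Let $P_w$ be the
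projection of $\mathcal R$ onto its $U_w$-invariants. Since $A_r$ commutes with $K$, we
have $\tr(P_wA_r^k)=\tr(P_UA_r^k)$ for all $w\in\cS_\ell$. It thus suffices to prove that
\begin{equation}\label{overlap}
\sum_{w\in\cS_\ell}P_w\leq12\quad\text{on }\mathcal R .
\end{equation}

Put $\iota=1$ if $p=2$ and $\iota=0$ otherwise. We claim that $P_wP_{w'}=0$ if the last
common ancestor of $w,w'\in\cS_\ell$ has depth $j$ with
$1+\iota\leq j\leq\ell-1-\iota$. We may assume that $w=[0]^*$ and $w'=[c]^*$ with
$\ord_pc=j$. Let $t\in p^{r-1-\iota-j}\Z_p$. Then $t\in p^{r-\ell}\Z_p$, and
$p\mid tc$, $p^{r-1}\mid2tc$, $p^r\mid tc^2$. Hence $U_{w'}$ contains
\[
\bn^-(c)\bn(t)\bn^-(-c)=\begin{pmatrix}1-tc&t\\-tc^2&1+tc\end{pmatrix}
\equiv\bn\Big(\frac{t}{1+tc}\Big)\ba(1-2tc)\pmod{K(r)} .
\]
The first factor on the right lies in $U_w$, and $1-2tc$ runs over $1+p^{r-1}\Z_p$.
Therefore
\[
P_wP_{w'}=P_w\,\bn(p^{r-1}x_1)\,\ba(1+p^{r-1}x_2)\,P_{w'}\qquad(x_1,x_2\in\Z_p).
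\]
Averaging over $x_1$ and $x_2$ inserts the projection onto the spaces $\cH_{r,1}(Z)$ with
$Z_{21}=Z_{11}=0$. No such $Z$ is invertible, and the claim follows.

Let $p$ be odd. By the claim, the projections $P_w$ belonging to the descendants $w$ of a
fixed $v\in\cS_1$ are mutually orthogonal. Each is at most $P_v$, because
$U_v\subset U_w$. So the sum in \eqref{overlap} is at most $\sum_{v\in\cS_1}P_v$. The
latter acts on $\cH_{r,1}(Z)$ as the number of eigenlines of $Z$. This is at most $2$,
since an invertible matrix of trace zero is not scalar.

Let $p=2$. If $\ell\leq3$, then $|\cS_\ell|\leq12$. If $\ell\geq4$, we split $\cS_\ell$
into $12$ classes, so that the members of a class have a common ancestor of depth $2$ and
no two of them are siblings. Within each class the $P_w$ are mutually orthogonal by the
claim.
\end{proof}

\subsection{Cusp forms for ${\rm GL}_2$}
Fix a real smooth function $W_1$ supported in $[1/2,2]$, with $W_1(t)=W_1(1/t)$ and
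$\int_0^\infty W_1(t)^2\dd t/t=1$. Put $V=W_1^2$ and $W(t)=t^{1/4}W_1(t)$. Let
$\bk(\theta)\in G_\infty$ be the rotation matrix of angle $\theta$, and let $\partial$
denote differentiation along right translation by $\bk(\theta)$. The following
construction is familiar from the Kirillov model.

\begin{lemma}\label{vector}
There is a smooth function $\phi_f$ on ${\rm PSL}_2(\Z)\backslash G_\infty$ such that
$\phi_f$ and $\partial\phi_f$ are bounded and
\[
\phi_f(\bn(x)\ba(y))=\sum_{m\geq1}\frac{\lambda_f(m)}{\sqrt m}W(my)e(mx).
\]
\end{lemma}

\begin{proof}
The usual lift $\phi_0$ of $f$ to $G_\infty$ is bounded together with all its
derivatives, and
\[
\phi_0(\bn(x)\ba(y))=\sum_{m\neq0}\frac{\lambda_f(|m|)}{\sqrt{|m|}}W_0(my)e(mx).
\]
For $y>0$ we have $W_0(y)=y^{k/2}e^{-2\pi y}$ if $f$ is holomorphic of weight $k$, and
$W_0(y)=y^{1/2}K_{i\mu}(2\pi y)$ if $f$ is a Maass form with spectral parameter $\mu$. In
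both cases $W_0(y)\neq0$ for large $y$. After translating $\phi_0$ on the right by a
suitable $\ba(y_0)$, we may assume that $W_0$ has no zero in $[1/2,2]$. Choose a Schwartz
function $\eta$ such that $\int\eta(t)e(ty)\dd t$ equals $W(y)/W_0(y)$ on $[1/2,2]$ and
vanishes elsewhere. Then $\phi_f(h)=\int\phi_0(h\bn(t))\eta(t)\dd t$ has the stated
expansion. Its derivatives are bounded because ${\rm Ad}\,\bn(t)$ is polynomial in $t$.
\end{proof}

For primitive $\chi$ modulo $q>1$, Rankin--Selberg theory (see \cite[Chapter~5]{IK})
shows that $\Lambda(s,\chi)=q^{2s}\gamma(s)L(s,f\otimes g\otimes\chi)$ is entire and
bounded in vertical strips, and that
\[
\Lambda(s,\chi)=\epsilon_\chi\Lambda(1-s,\overline\chi),\qquad|\epsilon_\chi|=1 .
\]
Here $\gamma(s)=\prod_{j=1}^4\Gamma_{\mathbb R}(s+\mu_j)$ depends only on $f$, $g$ and
$\chi(-1)$. The $\mu_j$ have non-negative real parts and are permuted by complex
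conjugation. We put
\[
S_\chi(N)=\sum_{m\geq1}\frac{\lambda_f(m)\lambda_g(m)\chi(m)}{\sqrt m}
V\Big(\frac mN\Big).
\]

\begin{lemma}\label{AFE}
For primitive $\chi$ modulo $q>1$,
\[
|L(1/2,f\otimes g\otimes\chi)|^2\ll(\log q)^3\int_0^\infty
\frac{|S_\chi(N)|^2}{(1+N/q^2)^2}\frac{\dd N}N .
\]
\end{lemma}

\begin{proof}
The Mellin transform $\widetilde V(s)$ is even and entire, decays rapidly in vertical
strips, and has $\widetilde V(0)=1$. Put
\[
I(\chi)=\frac1{2\pi i}\int_{(2)}\frac{\Lambda(1/2+s,\chi)}{q\gamma(1/2)}
\widetilde V(s)\frac{\dd s}s .
\]
A contour shift and the functional equation give
$L(1/2,f\otimes g\otimes\chi)=I(\chi)+\epsilon_\chi\overline{I(\chi)}$. On the line of
integration,
\[
\widetilde V(s)L(1/2+s,f\otimes g\otimes\chi)
=L(1+2s,\chi^2)\int_0^\infty S_\chi(N)N^{-s}\frac{\dd N}N .
\]
Since $S_\chi(N)=0$ for $N\leq1/2$, it follows that
\[
I(\chi)=\int_{1/2}^\infty S_\chi(N)\sum_{c\geq1}\frac{\chi^2(c)}c
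\mathcal K\Big(\frac{c^2N}{q^2}\Big)\frac{\dd N}N,\qquad
\mathcal K(t)=\frac1{2\pi i}\int_{(2)}\frac{\gamma(1/2+s)}{\gamma(1/2)}t^{-s}
\frac{\dd s}s .
\]
We have $\mathcal K(t)\ll(1+t)^{-2}$; for $t\leq1$ move the contour to
${\rm Re}\,s=-1/4$. The sum over $c$ is therefore $\ll(1+N/q^2)^{-2}\log q$, and the
Cauchy--Schwarz inequality completes the proof.
\end{proof}

\section{The set-up}

From now on $q=p^n$ with $n\geq2$. Theorem~\ref{main} rests on the following estimate.

\begin{proposition}\label{prop}
For all admissible $\phi$ and $\psi$ we have
\[
\tr A_n(\phi,\psi)^3\ll n^3p^2q^2,
\]
with an absolute implied constant.
\end{proposition}

In this section we deduce the theorem. The proposition is proved in Sections~\ref{sec4}
and~\ref{sec5}.

\subsection{Inserting the characters}
For primitive $\chi$ modulo $q$, define
\[
\Phi_\chi(\phi,\psi)=\sum_{k,l\bmod q}\overline\chi(k-l)\,\phi_{[k]_n}
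\overline{\psi_{[l]_n}} .
\]

\begin{lemma}\label{characters}
For admissible $\phi$ and $\psi$,
\[
\sideset{}{^*}\sum_{\chi\bmod q}\|\Phi_\chi(\phi,\psi)\|_2^6\ll n^3p^2q^7 .
\]
\end{lemma}

\begin{proof}
Let $J:\ell^2(\Omega_n)\to L^2(X)$ be the $K$-equivariant map
$J\omega=\sum\omega(a,b)F_{ab}$. Then $JJ^*=A_n$, and we put $M=J^*J$. Define
$\omega_\chi([k],[l])=(q\varphi(q))^{-1/2}\overline\chi(k-l)$ for $p\nmid k-l$, and let
$\omega_\chi$ vanish on the rest of $\Omega_n$. The vectors $\omega_\chi$ are orthonormal
and invariant under $U=\bn(\Z_p)$. By primitivity,
$\sum_{t\bmod p}\overline\chi(u+tp^{n-1})=0$ for every $u$. So the sibling averages
contribute nothing to $J\omega_\chi$, and
$\Phi_\chi(\phi,\psi)=(q\varphi(q))^{1/2}J\omega_\chi$. By Jensen's inequality,
\[
\|\Phi_\chi(\phi,\psi)\|_2^6\leq q^6\langle M\omega_\chi,\omega_\chi\rangle^3
\leq q^6\langle M^3\omega_\chi,\omega_\chi\rangle .
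\]
The sum over $\chi$ of the last inner product is at most the trace of $M^3$ on the
$U$-invariant vectors. Since $J$ is equivariant, this trace equals $\tr(P_UA_n^3)$. Now
apply Lemma~\ref{fraction} with $\ell=r=n$, and Proposition~\ref{prop}.
\end{proof}

Take $\phi_f$ and $\phi_g$ from Lemma~\ref{vector}, and put
\[
\Phi_\chi=\Phi_\chi(\phi_f,\phi_g),\qquad
B(\chi)=q^{-1}\big(\|\Phi_\chi\|_2^2+\|\partial\Phi_\chi\|_2^2\big).
\]
We have $\partial\Phi_\chi=\Phi_\chi(\partial\phi_f,\phi_g)+
\Phi_\chi(\phi_f,\partial\phi_g)$, and $\phi_f,\phi_g,\partial\phi_f,\partial\phi_g$ are
bounded multiples of admissible functions. Lemma~\ref{characters} therefore gives
\begin{equation}\label{Bcube}
\sideset{}{^*}\sum_{\chi\bmod q}B(\chi)^3\ll n^3p^2q^4 .
\end{equation}

\subsection{Taking the constant term}

\begin{lemma}\label{constant}
For primitive $\chi$ modulo $q$ and $N_0>0$,
\[
\int_0^{N_0}|S_\chi(N)|^2\frac{\dd N}N\ll\Big(1+\frac{N_0}{q^2}\Big)B(\chi).
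\]
\end{lemma}

\begin{proof}
For $k\in\Z$ the matrix $\bn(k)\ba(q)$ lies in $\Gamma$. Hence every $K$-invariant $\phi$
satisfies
\[
\phi_{[k]_n}\big(\bn(x)\ba(y),1\big)=\phi\big(\bn((x-k)/q)\ba(y/q),1\big).
\]
Insert the expansions of Lemma~\ref{vector} into $\Phi_\chi$, and recall that
$\lambda_g$ is real. With $\tau(\overline\chi)$ the Gauss sum, we have
\[
\sum_{k,l\bmod q}\overline\chi(k-l)e\Big(\frac{m_2l-m_1k}q\Big)
=q\,\tau(\overline\chi)\chi(-m_1)\,\mathbf 1_{m_1\equiv m_2\bmod q}.
\]
Integration over $x$ then leaves only the terms $m_1=m_2$, so that
\[
\int_0^1\Phi_\chi\big(\bn(x)\ba(y),1\big)\dd x
=\chi(-1)\,q\,\tau(\overline\chi)\,(y/q)^{1/2}S_\chi(q/y).
\]
Put $\Psi=|\Phi_\chi|^2+|\partial\Phi_\chi|^2$ and $y_0=q/N_0$. The Cauchy--Schwarz
inequality in $x$ and the Sobolev inequality in $\theta$ give
\begin{equation}\label{strip}
q^2\int_0^{N_0}|S_\chi(N)|^2\frac{\dd N}N\ll
\int_{y_0}^\infty\!\int_0^1\!\int_0^\pi
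\Psi\big(\bn(x)\ba(y)\bk(\theta),1\big)\frac{\dd\theta\dd x\dd y}{y^2}.
\end{equation}
By \eqref{action}, $\bn(t)\ba(u)\Phi_\chi=\chi(u)\Phi_\chi$ for $t\in\Z_p$ and
$u\in\Z_p^\times$. So $\Psi$ is invariant under the elements of $K$ that are upper
triangular modulo $q$, and $\Psi(\,\cdot\,,1)$ is a function on
$\Gamma_0(q)\backslash G_\infty$. This quotient has volume $O(q)$. The mean of
$\Psi(\,\cdot\,,1)$ over it is $\int_X\Psi=qB(\chi)$, because ${\rm SL}_2(\Z)$ is
transitive on $\cS_n$. Finally, by \cite[Lemma~2.10]{I}, each $\Gamma_0(q)$-orbit has at
most $1+10/(qy_0)$ points with $0\leq x<1$ and $y>y_0$. The right side of \eqref{strip}
is thus $\ll(1+N_0/q^2)q^2B(\chi)$.
\end{proof}

We split the integral in Lemma~\ref{AFE} at the points $2^jq^2$ with $j\geq0$, and apply
Lemma~\ref{constant} to each piece. This gives
\[
|L(1/2,f\otimes g\otimes\chi)|^2\ll(\log q)^3B(\chi).
\]
Since $n\ll\log q$, Theorem~\ref{main} now follows from \eqref{Bcube}.
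Corollary~\ref{cor} is an immediate consequence.

\section{Cauchy and regrouping}\label{sec4}

Let $\phi$ and $\psi$ be admissible, and put $D=\lceil n/3\rceil$. Then $D\leq n/2$ for
all $n\geq2$. For $1\leq d\leq D$ and $(v,w)\in\Omega_d$, consider the family of all
$F_{ab}$ such that $a,b\in\cS_n$ descend from $v,w$ respectively. Let $A_{vw}$ be the
operator attached to this family, and $M_{vw}$ its Gram matrix. For each $d$ we have
\begin{equation}\label{blocks}
A_n=\sum_{(v,w)\in\Omega_d}A_{vw}.
\end{equation}

\subsection{Estimation of the smallest blocks}
For $r\geq1$ and $p\nmid\alpha$, put
\[
\Theta_r(\alpha)=p^{-r/2}\sum_{k\bmod p^r}e\Big(\frac{\alpha k}{p^r}\Big)\phi_{[k]_r}.
\]

\begin{lemma}\label{L4}
We have $\|\Theta_r(\alpha)\|_4^4\ll r$.
\end{lemma}

\begin{proof}
The norm does not depend on $\alpha$, since $\ba(\alpha)\Theta_r(\alpha)=\Theta_r(1)$.
Put
\[
\xi_{r,k}=\phi_{[k]_r}-\frac1p\sum_{t\bmod p}\phi_{[k+tp^{r-1}]_r},\qquad
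C_r(u)=\sum_{k\bmod p^r}\xi_{r,k+u}\overline{\xi_{r,k}},
\]
so that $\xi_{r,k}=\phi^\flat_{[k]_r}$ when $r\geq2$. The unitary Fourier transform of
$k\mapsto\xi_{r,k}$ equals $\Theta_r(\alpha)$ for $p\nmid\alpha$ and vanishes for
$p\mid\alpha$. By Parseval's identity,
\begin{equation}\label{parseval}
(1-1/p)\,p^{2r}\|\Theta_r(1)\|_4^4=\sum_{u\bmod p^r}\|C_r(u)\|_2^2 .
\end{equation}
The term $u=0$ is $O(p^{2r})$. For $1\leq\ell\leq r$ we have
$\xi_{r,k_0+p^{r-\ell}k}=\bn(k_0)\ba(p^{r-\ell})\xi_{\ell,k}$. Thus $C_r(p^{r-\ell}u)$ is
a sum of $p^{r-\ell}$ translates of $C_\ell(u)$, and the right side of \eqref{parseval}
is
\[
\ll p^{2r}+\sum_{\ell=1}^rp^{2(r-\ell)}\Sigma_\ell,\qquad\text{where}\quad
\Sigma_\ell=\sum_{\substack{u\bmod p^\ell\\p\nmid u}}\|C_\ell(u)\|_2^2 .
\]
It remains to show that $\Sigma_\ell\ll p^{2\ell}$. Let $U=\bn(\Z_p)$.

Suppose that $\ell\geq2$. For every $k$ we have
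$C_\ell(u)=p^\ell P_U(\xi_{\ell,k+u}\overline{\xi_{\ell,k}})$. We average over $k$ and
use \eqref{traces}, Lemma~\ref{fraction} and \eqref{trace1}. This gives
\[
\Sigma_\ell\leq p^\ell\tr\big(P_UA_\ell(\phi,\phi)\big)\ll p^{2\ell}.
\]

Suppose that $\ell=1$. The bound is trivial for $p=2$, so let $p$ be odd. For
$(a,b)\in\Omega_1$, the function $F_0=P_K(\phi_a\overline{\phi_b})$ does not depend on
$(a,b)$. Put $F'_{ab}=\phi_a\overline{\phi_b}-F_0$, and let $A'$ be the operator attached
to the family $(F'_{ab})$. Let $C'(u)=\sum_{k\bmod p}\phi_{[k+u]}\overline{\phi_{[k]}}$.
Then $C_1$ is obtained from $C'$ by subtracting its mean over $u$. Hence, pointwise on
$X$,
\[
\sum_{u\bmod p}|C_1(u)|^2\leq\sum_{u\bmod p}|C'(u)-pF_0|^2 .
\]
For $p\nmid u$ and every $k$ we have $C'(u)-pF_0=pP_UF'_{[k+u],[k]}$. It follows that
\[
\Sigma_1\leq4p^2+p\tr(P_UA').
\]
Each eigenspace of $A'$ with non-zero eigenvalue is a representation of
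${\rm PGL}_2(\mathbb F_p)$. It does not contain the trivial character, since
$P_KF'_{ab}=0$. Nor does it contain the quadratic character of the determinant, since
that character is non-trivial on the stabilizer of $(a,b)$. Every other irreducible
representation of ${\rm PGL}_2(\mathbb F_p)$ has dimension $p-1$, $p$ or $p+1$, and its
$U$-invariants have dimension $0$, $1$ or $2$ respectively. Therefore
$\tr(P_UA')\leq\frac2{p-1}\tr A'\ll p$, as required.
\end{proof}

\begin{lemma}\label{small}
There is an absolute constant $c_0>0$ such that $M_{vw}\leq c_0n$ for all
$(v,w)\in\Omega_D$.
\end{lemma}

\begin{proof}
We may assume that $v=[0]_D$ and $w=[0]_D^*$. Put $r=n-D$. The descendants of $v$ and $w$
in $\cS_n$ are $[p^Dk]$ and $[p^Dl]^*$, with $k$ and $l$ modulo $p^r$. Since $3D\geq n$,
\eqref{action} shows that $\bn(p^Dt)$ replaces $k$ by $k+t$ and fixes $l$. By symmetry,
$\bn^-(p^Dt)$ replaces $l$ by $l+t$ and fixes $k$. So $M_{vw}$ is a convolution operator
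on $(\Z/p^r\Z)^2$. Its eigenvalues are the numbers
$\|\widehat\phi(\alpha)\overline{\widehat\psi(\beta)}\|_2^2$, where
\[
\widehat\phi(\alpha)=p^{-r/2}\sum_{k\bmod p^r}e\Big(\frac{\alpha k}{p^r}\Big)
\phi^\flat_{[p^Dk]},\qquad
\widehat\psi(\beta)=p^{-r/2}\sum_{l\bmod p^r}e\Big(\frac{\beta l}{p^r}\Big)
\psi^\flat_{[p^Dl]^*}.
\]
Now $\widehat\phi(\alpha)$ vanishes if $p\mid\alpha$, and equals
$\ba(p^D)\Theta_r(\alpha)$ otherwise. The same description applies to
$\widehat\psi(\beta)$ after translation by
$\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. By Lemma~\ref{L4}, each
eigenvalue is at most
$\|\widehat\phi(\alpha)\|_4^2\|\widehat\psi(\beta)\|_4^2\ll n$.
\end{proof}

\subsection{Estimation of the larger blocks}
For $r\geq2$, let $H_r$ be the supremum of $\tr A_r(\phi,\psi)^2$ over all admissible
pairs. It is finite by \eqref{trace1}.

\begin{lemma}\label{large}
For $1\leq d\leq D$,
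\[
\sum_{(v,w)\in\Omega_d}\|(A_{vw}-c_0n)_+\|_{\HS}^2\leq12\sum_{d\leq i<D}H_{n-i}.
\]
\end{lemma}

\begin{proof}
The entries of $M_{vw}$ are
\[
I=\langle F_{ab},F_{a'b'}\rangle
=\big\langle\phi^\flat_a\overline{\phi^\flat_{a'}},\,
\psi^\flat_b\overline{\psi^\flat_{b'}}\big\rangle .
\]
Let $i$ be the depth of the last common ancestor of $a$ and $a'$, with $i=n$ if $a=a'$.
Define $j$ in the same way for $b$ and $b'$. Then $i,j\geq d$. The entries with
$\min(i,j)\geq D$ form a direct sum of matrices covered by Lemma~\ref{small}. By
Lemma~\ref{positive}, it therefore suffices to bound the sum of $|I|^2$ over all
$(v,w)\in\Omega_d$ and all entries with $\min(i,j)<D$.

\emph{The case $i\neq j$.} We show that $I=0$. By symmetry let $i<j$, so that
$i\leq D-1\leq n-2$. After applying an element of $K$, we have $a'=[0]$ and $b=[0]^*$.
Then $a=[k]$ with $\ord_pk=i$, and $b'=[l]^*$ with $p^{i+1}\mid l$. As $x$ runs over
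$1+p^{n-1-i}\Z_p$, the element $\ba(x)$ fixes $a'$, $b$ and $b'$, and moves $a$ uniformly
through its siblings. Since $I$ is unchanged by this action, it vanishes by
\eqref{meanzero}.

\emph{The case $i=j$.} Put $r=n-i$. As $1\leq i<n/3$, we have $2\leq2i<r$. Fix the pair
$(v',w')\in\Omega_i$ of last common ancestors; it determines $(v,w)$. We may assume that
$v'=\sigma K$ and $w'=\sigma^{-1}K$, where $\sigma=\ba(p^i)$. Put
\[
R=\sigma A_r(\phi,\phi)\sigma^{-1},\qquad R'=\sigma^{-1}A_r(\psi,\psi)\sigma .
\]
By \eqref{reroot}, the functions $\phi^\flat_a\overline{\phi^\flat_{a'}}$ in question form
part of the $\sigma$-translate of the family defining $A_r(\phi,\phi)$. The same holds
for $\psi$ with $\sigma^{-1}$. Hence, by \eqref{traces}, the entries belonging to
$(v',w')$ contribute at most $\tr(RR')$.

Let $U=\bn(p^{r-i}\Z_p)$ and $U^-=\bn^-(p^{r-i}\Z_p)$. Then
\begin{align*}
\sigma^{-1}U\sigma&=\bn(p^{r-2i}\Z_p)\subset K,&\sigma U\sigma^{-1}&\subset K(r),\\
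\sigma U^-\sigma^{-1}&=\bn^-(p^{r-2i}\Z_p)\subset K,&\sigma^{-1}U^-\sigma&\subset K(r).
\end{align*}
The first line shows that $P_U$ commutes with $R$ and that $P_UR'=R'$. The second shows
that $P_{U^-}$ commutes with $R'$ and that $P_{U^-}R=R$. The Cauchy--Schwarz inequality
and Lemma~\ref{fraction} with $\ell=2i$ now give
\[
\tr(RR')=\tr(RP_U\cdot R'P_{U^-})
\leq\tr(P_UR^2)^{1/2}\tr(P_{U^-}R'^{\,2})^{1/2}\leq\frac{12H_r}{|\cS_{2i}|}.
\]
By \eqref{sizes} there are $|\cS_{2i}|$ pairs $(v',w')$, and summing over $i$ completes
the proof.
\end{proof}

\subsection{Assembling the blocks}
Put $T_d=c_0n|\cS_d|$.

\begin{lemma}\label{tail}
For $1\leq d\leq D$,
\[
\|(A_n-T_d)_+\|_{\HS}^2\leq12|\cS_d|\sum_{d\leq i<D}H_{n-i}.
\]
In particular, $A_n\leq T_D$.
\end{lemma}

\begin{proof}
For $(v,w)\in\Omega_d$, let $Q_{vw}$ be the projection onto the sum of the spaces
$\cH_{n,d}(Z)$ with $Z$ invertible and $Zv=w$. A given $Z$ occurs for at most $|\cS_d|$
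pairs $(v,w)$, because $v$ determines $w$. Thus $\sum Q_{vw}\leq|\cS_d|$. Moreover, the
Cauchy--Schwarz inequality in each space $\cH_{n,d}(Z)$ gives
\begin{equation}\label{CS}
\Big\|\sum_{(v,w)}Q_{vw}\xi_{vw}\Big\|_2^2\leq|\cS_d|\sum_{(v,w)}\|\xi_{vw}\|_2^2
\qquad(\xi_{vw}\in L^2(X)).
\end{equation}
Put $E_{vw}=(A_{vw}-c_0n)_+$ and $E=\sum E_{vw}$. By Lemma~\ref{support}, the range of
$A_{vw}$ lies in that of $Q_{vw}$. Hence $E_{vw}=Q_{vw}E_{vw}$ and
$A_{vw}\leq c_0nQ_{vw}+E_{vw}$. Summing, we get $A_n\leq T_d+E$ by \eqref{blocks}.
Applying \eqref{CS} to the images of an orthonormal basis gives
$\|E\|_{\HS}^2\leq|\cS_d|\sum\|E_{vw}\|_{\HS}^2$. The result follows from
Lemmas~\ref{positive} and~\ref{large}.
\end{proof}

\section{The end game}\label{sec5}

We first bound $H_n$ by induction on $n$. For $\lambda,T\geq0$ we have
$\lambda^2\leq2T\lambda+(\lambda-T)_+^2$. Summing this over the eigenvalues of $A_n$, and
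using \eqref{trace1} and Lemma~\ref{tail}, we find that
\[
H_n\leq48\,T_d\,p^{2n}+12|\cS_d|\sum_{d\leq i<D}H_{n-i}\qquad(1\leq d\leq D).
\]
Put $h_r=H_r/(rp^{2r})$. By \eqref{sizes},
\begin{equation}\label{recursion}
h_n\leq72c_0p^d+18p^d\sum_{d\leq i<D}p^{-2i}h_{n-i}.
\end{equation}
Let $d_1$ be the least integer with $p^{d_1}\geq48$, so that $p^{d_1}<48p$. We claim that
$h_n\leq144c_0p^{d_1}$ for all $n\geq2$. If $D\leq d_1$, we take $d=D$ in
\eqref{recursion}, and the sum is empty. If $D>d_1$, we take $d=d_1$. The indices $n-i$
then lie between $2$ and $n-1$, and
\[
18p^{d_1}\sum_{i\geq d_1}p^{-2i}\leq24p^{-d_1}\leq\tfrac12 .
\]
The claim follows by induction. Inserting it into Lemma~\ref{tail}, we obtain
\begin{equation}\label{final}
H_n\ll npq^2,\qquad\|(A_n-T_d)_+\|_{\HS}^2\ll np^{1-d}q^2\quad(1\leq d\leq D).
\end{equation}

By Lemma~\ref{tail}, all eigenvalues $\lambda$ of $A_n$ lie in $[0,T_D]$. If
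$\lambda\leq2T_1$, then $\lambda^3\leq2T_1\lambda^2$. Otherwise
$2T_d<\lambda\leq2T_{d+1}$ for some $1\leq d<D$, and then
$\lambda^3\leq8T_{d+1}(\lambda-T_d)^2$. Since $T_d\ll np^d$, we conclude from
\eqref{final} that
\[
\tr A_n^3\leq2T_1H_n+8\sum_{1\leq d<D}T_{d+1}\|(A_n-T_d)_+\|_{\HS}^2\ll n^3p^2q^2 .
\]
This proves Proposition~\ref{prop}, and with it Theorem~\ref{main}.

\begin{thebibliography}{ABK+}

\bibitem[ABK+]{A} A.~Adve, J.~Bonifacio, P.~Kravchuk, D.~Maz\'a\v c, S.~Pal,
A.~Radcliffe and G.~Rogelberg, \emph{Weyl bound for trilinear periods via conformal
bootstrap}, arXiv:2508.20576.

\bibitem[BR10]{BR} J.~Bernstein and A.~Reznikov, \emph{Subconvexity bounds for triple
$L$-functions and representation theory}, Ann. of Math. (2) \textbf{172} (2010),
1679--1718.

\bibitem[BJN23]{BJN} V.~Blomer, S.~Jana and P.~D. Nelson, \emph{The Weyl bound for triple
product $L$-functions}, Duke Math. J. \textbf{172} (2023), 1173--1234.

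\bibitem[BM15]{BM} V.~Blomer and D.~Mili\'cevi\'c, \emph{$p$-adic analytic twists and
strong subconvexity}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{48} (2015), 561--605.

\bibitem[HB78]{HB} D.~R. Heath-Brown, \emph{The twelfth power moment of the Riemann
zeta-function}, Quart. J. Math. Oxford (2) \textbf{29} (1978), 443--462.

\bibitem[HK22]{HK} P.~Humphries and R.~Khan, \emph{The twelfth moment of Hecke
$L$-functions in the weight aspect}, arXiv:2207.00543.

\bibitem[Iwa02]{I} H.~Iwaniec, \emph{Spectral methods of automorphic forms}, 2nd ed.,
Grad. Stud. Math. 53, Amer. Math. Soc., 2002.

\bibitem[IK04]{IK} H.~Iwaniec and E.~Kowalski, \emph{Analytic number theory}, Amer. Math.
Soc. Colloq. Publ. 53, Amer. Math. Soc., 2004.

\bibitem[Jut04]{J} M.~Jutila, \emph{The twelfth moment of central values of Hecke
series}, J. Number Theory \textbf{108} (2004), 157--168.

\bibitem[Mia25]{Mi} X.~Miao, \emph{Spectral reciprocity for the first moment of triple
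product $L$-functions and applications}, arXiv:2501.10418.

\bibitem[MZ25]{MZ1} X.~Miao and H.~Zhang, \emph{The Weyl bound for triple product
$L$-functions in the cubic level}, arXiv:2508.13746.

\bibitem[MZ26]{MZ2} X.~Miao and H.~Zhang, \emph{Sixth and twelfth moments of Dirichlet
$L$-functions in prime power moduli}, arXiv:2611.24820.

\bibitem[MV10]{MV} Ph.~Michel and A.~Venkatesh, \emph{The subconvexity problem for
${\rm GL}_2$}, Publ. Math. IH\'ES \textbf{111} (2010), 171--271.

\bibitem[Mil16]{MD} D.~Mili\'cevi\'c, \emph{Sub-Weyl subconvexity for Dirichlet
$L$-functions to prime power moduli}, Compos. Math. \textbf{152} (2016), 825--875.

\bibitem[MW21]{MW} D.~Mili\'cevi\'c and D.~White, \emph{Twelfth moment of Dirichlet
$L$-functions to prime power moduli}, Ann. Sc. Norm. Super. Pisa Cl. Sci. \textbf{22}
(2021), 1879--1898.

\bibitem[Sun24]{S} Q.~Sun, \emph{Bounds for ${\rm GL}_2\times{\rm GL}_2$ $L$-functions in
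the depth aspect}, Manuscripta Math. \textbf{174} (2024), 429--451.

\bibitem[Wan26]{W} Z.~Wang, \emph{Weyl bounds for ${\rm GL}_2\times{\rm GL}_2$
Rankin--Selberg $L$-functions via short spectral moments}, arXiv:2610.27804.

\bibitem[Zhu25]{Z} T.~Zhu, \emph{Subconvexity for ${\rm GL}_2\times{\rm GL}_2$
$L$-functions in the depth aspect}, arXiv preprint, February 2025.

\end{thebibliography}
\end{document}
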